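\documentclass[10pt]{amsart}
\usepackage{amsthm, amsmath, amssymb}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{defn}[equation]{Definition}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Pd}{\mathcal{P}_d}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title[Polynomial Carleson operators along primes]{Polynomial Carleson operators along the integers, the primes and thin subsets of primes}
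\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Carleson operator along the primes is bounded on $\ell^r(\Z)$ for every $1<r<\infty$, with no restriction on the modulation parameter. The supremum may be extended to all real polynomial phases of a given degree, and the primes may be replaced by Piatetski--Shapiro primes. On the way we obtain the discrete analogue of Lie's polynomial Carleson theorem, with the linear terms included.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

The theorem of Carleson \cite{C} and Hunt \cite{Hu} on the convergence of Fourier series has a well known counterpart on the integers, see \cite{CP}. With $e(t)=e^{2\pi it}$, it says that the operator
\begin{align}\label{carl}
f\mapsto\sup_{\theta\in\R}\Big|\sum_{n\ne0}f(x-n)\frac{e(\theta n)}{n}\Big|
\end{align}
is bounded on $\ell^r(\Z)$ for $1<r<\infty$. Two arithmetic extensions of this fact have been sought over the last decade.

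In the first one $\theta n$ is replaced by a polynomial. On the real line, Stein and Wainger \cite{SW} treated polynomials without linear term and Lie \cite{Lie} treated all polynomials of bounded degree; see also \cite{ZK, BDJST}. On the integers, a question of Pierce led to the work of Krause and Lacey \cite{KL} and of Krause and Roos \cite{KR1, KR2} on monomial phases. Krause \cite{K} then proved the full analogue of the Stein--Wainger theorem. In all these discrete results the linear term is absent. Once it is admitted, the operator is invariant under polynomial modulations, and the coefficients can no longer be divided into major and minor arcs. To the best of our knowledge, the discrete analogue of Lie's theorem has been open in every degree $d\ge2$.

In the second one $n$ is restricted to the set of primes $\mathbf P$. Without modulations the theory is well developed: the maximal function was bounded by Bourgain and Wierdl \cite{B, W}, the Hilbert transform by Mirek and Trojan \cite{MT}, and the maximal function along thin subsets of primes by Mirek \cite{M}. Cladek, Henriot, Krause, {\L}aba and Pramanik \cite{CHKLP} bounded the analogue of \eqref{carl} along the primes for $3/2<r<4$, provided that $\theta$ is confined to a small set, such as a finite union of lacunary sets. They left the unrestricted supremum open. Wiener--Wintner and double recurrence theorems along the primes have appeared recently \cite{FFKLMS, FK}, but we know of no bound for the full Carleson operator. We shall prove the following.

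\begin{thm}\label{thm0}
For every $1<r<\infty$ there is $C>0$ such that, for all $f\in\ell^r(\Z)$,
\[
\bigg\|\sup_{\theta\in\R}\Big|\sum_{p\in\pm\mathbf P}f(x-p)\,e(\theta p)\frac{\log|p|}{p}\Big|\bigg\|_{\ell^r_x(\Z)}\le C\|f\|_{\ell^r(\Z)}.
\]
\end{thm}

Both extensions can in fact be made at once. Let $\Pd$ be the space of real polynomials of degree at most $d\in\N$. For an even weight $w:\Z\to\C$ put
\[
\mathcal C_d^wf(x)=\sup_{R\in\Pd}\ \sup_{N\in\N}\Big|\sum_{0<|n|\le N}w(n)f(x-n)\frac{e(R(n))}{n}\Big|.
\]
We extend the von Mangoldt function $\Lambda$ to an even function with $\Lambda(0)=0$. Our main results are the next two theorems.

\begin{thm}\label{thmZ}
The operator $\mathcal C^1_d$ is bounded on $\ell^r(\Z)$ for all $d\in\N$ and $1<r<\infty$.
\end{thm}

\begin{thm}\label{thmP}
The operator $\mathcal C^\Lambda_d$ is bounded on $\ell^r(\Z)$ for all $d\in\N$ and $1<r<\infty$.
\end{thm}

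The proper prime powers contribute a summable kernel, so Theorem \ref{thm0} is contained in the case $d=1$ of Theorem \ref{thmP}. We can also pass to the Piatetski--Shapiro primes $\mathbf P_\g=\mathbf P\cap\{\lfloor m^{1/\g}\rfloor:m\in\N\}$, which have density zero in $\mathbf P$.

\begin{thm}\label{thmPS}
Let $d\in\N$ and $1-2^{-d-12}\le\g<1$. Let $w(n)=|n|^{1-\g}\log|n|$ if $|n|\in\mathbf P_\g$, and $w(n)=0$ otherwise. Then $\mathcal C_d^w$ is bounded on $\ell^r(\Z)$ for all $1<r<\infty$.
\end{thm}

By Calder\'on's transference principle these inequalities hold in every invertible measure preserving system. We have not optimized the range of $\g$, and we say nothing about the endpoint $r=1$. The constants in the theorems on primes are ineffective.

Our starting point is the comparison method of \cite{M}. There an operator along a thin set is dominated by the operator along a larger set plus a sum of single scale errors. The errors are shown to decay by means of the Fourier expansion of the sawtooth function, Vaughan's identity and van der Corput's inequality. We use this comparison twice: to go from $\mathbf P_\g$ to $\mathbf P$, and to go from $\Lambda$ to a sum of Ramanujan sums. Plancherel's theorem cannot handle a supremum over modulations, so the errors will be measured by Gowers norms. This substitution was made for bilinear averages in \cite{Da, FK}; see also \cite{KMTT, FFKLMS}, and \cite{SS} for the higher order analysis of $\mathbf P_\g$.

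In \cite{M} the theorem for the larger set was already available. Here it has to be proved, even for the integers, and this is the purpose of Lemma \ref{main}. The selection of trees in its proof descends from \cite{C, Hu, F, LT}. We arrange the argument so that \emph{any} bound $\s^{-C}$ for the number of trees of size $\s$ suffices: for bounded functions the John--Nirenberg inequality allows us to absorb this number in a high moment. We may therefore add to each selected phase all its rational translates of height at most $\s^{-C}$, and this removes the arithmetic resonances. The same freedom lets us treat the many frequencies of the primes by a union bound.

In Section \ref{sec2} we pass to a dyadic model and collect properties of polynomial phases. Section \ref{sec3} contains the single scale estimates and Section \ref{sec4} the main lemma. Theorems \ref{thmZ}, \ref{thmP} and \ref{thmPS} are proved in Sections \ref{sec5}, \ref{sec6} and \ref{sec7}.

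The degree $d$ is fixed from now on. We write $A\lesssim B$ if $A\le CB$ for a constant that may depend on $d$, $\g$, the Lebesgue exponents and an arbitrarily small $\e>0$. In contrast, constants $C$ occurring \emph{in exponents}, as well as $C_0,C_1,C_2,C_*$, depend on $d$ only. The average over a real interval $J$ is denoted by $\E_J$.

\section{Basic properties of dyadic grids and polynomial phases}\label{sec2}

\subsection{The dyadic model}
We use Petermichl's representation of the Hilbert kernel \cite{Pe}, in the form given in \cite{Hy}. For an interval $J$ let $h_J$ and $g_J$ vanish outside $J$ and take on its four quarters the values $(1,1,-1,-1)$ and $(-1,1,1,-1)$ respectively. Thus $g_J=h_{J^+}-h_{J^-}$, where $J^-,J^+$ are the left and right halves of $J$.

The function $\psi(v)=\int g_{[0,1)}(y+v)h_{[0,1)}(y)\,dy$ is odd and vanishes outside $[-1,1]$. It interpolates linearly the values $0,\frac34,0,-\frac14,0$ at the points $0,\frac14,\frac12,\frac34,1$, so $\int_0^1\psi=\frac18$. Put
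\[
K_k(t)=8\int_{2^k}^{2^{k+1}}\psi(t/\ell)\frac{d\ell}{\ell^2}=2^{-k}K_0(2^{-k}t).
\]
Then $K_0$ is odd, Lipschitz and supported in $[-2,2]$, and $\sum_{k\in\Z}K_k(t)=1/t$ for $t\neq0$. Consequently, for integers $n\ne0$, $k\ge0$ and $2^k\le N\le2^{k+1}$,
\begin{align}\label{trunc}
\Big|\sum_{j=0}^kK_j(n)-\frac{\one_{|n|\le N}}{n}\Big|\lesssim2^{-k}\one_{|n|\le2^{k+1}}.
\end{align}
Define
\begin{align*}
T^w_{k_0}f(x)&=\sup_{R\in\Pd}\sup_{k_1\ge k_0}\Big|\sum_{k=k_0}^{k_1}\sum_{n}K_k(n)w(n)f(x-n)e(R(n))\Big|,\\
M^wf(x)&=\sup_{k\ge0}2^{-k}\sum_{0<|n|\le2^{k+1}}|w(n)f(x-n)|.
\end{align*}
By \eqref{trunc}, uniformly in $k_0\ge0$,
\begin{align}\label{equiv}
\mathcal C_d^wf\lesssim T_0^wf+M^wf,\qquad T^w_{k_0}f\lesssim \mathcal C^w_df+M^wf.
\end{align}

Let $k_0\ge2$. Given $\bar k\ge k_0$, $\varrho\in[1,2)$ and $t_0\in\R$, the \emph{grid} $\D$ consists of the intervals $t_0+2^k\varrho\,[m,m+1)$ with $m\in\Z$ and $0\le k\le\bar k$. Those with $k\ge k_0$ form the family $\D^*$. A \emph{chain at} $s\in\R$ is a set of the form $\{J\in\D^*:s\in J,\ \ell_1\le|J|\le\ell_2\}$. For $R\in\Pd$ let $u_R(t)=e(R(\lfloor t\rfloor))$. For $f:\R\to\C$ put
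\[
\cS^wf(s)=\sup_{R\in\Pd}\sup_{\cR}\Big|\sum_{J\in\cR}g_J(s)\,\E_{t\in J}\,w(\lfloor s\rfloor-\lfloor t\rfloor)f(t)u_R(t)h_J(t)\Big|,
\]
where $\cR$ runs over the chains at $s$. All estimates for $\cS^w$ will be uniform in the grid.

\begin{lem}\label{transfer}
Let $k_0\ge2$, $1\le r<\infty$, $f\in\ell^r(\Z)$ and $f^\sharp(t)=f(\lfloor t\rfloor)$. Then
\[
\|T^w_{k_0}f\|_{\ell^r}\lesssim\sup_\D\|\cS^wf^\sharp\|_{L^r(\R)}+2^{-k_0}\|w\|_{\ell^\infty}\|f\|_{\ell^r}.
\]
\end{lem}

\begin{proof}
In the definition of $T^w_{k_0}$ we may replace $R(n)$ by $R(y)$, where $y=x-n$. If $\lfloor s\rfloor=x$ and $\lfloor t\rfloor=y$, then
\[
K_k(x-y)=K_k(s-t)+O(4^{-k}\one_{|x-y|\le2^{k+2}}),
\]
and these errors add up to a kernel of $\ell^1$ norm $O(2^{-k_0})$. Let $t_0$ be uniformly distributed in $[0,2^{\bar k}\varrho)$ and let $\ell=2^k\varrho$ with $k\le\bar k$. The expectation of $\sum_{|J|=\ell}|J|^{-1}g_J(s)h_J(t)$ is $\ell^{-1}\psi((s-t)/\ell)$. Integrating this against $8\,d\varrho/\varrho$ over $[1,2)$ gives $K_k(s-t)$. Now apply Minkowski's inequality and let $\bar k\to\infty$.
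\end{proof}

\subsection{Polynomial phases}
For $J\in\D$ and $R\in\Pd$ let
\[
\|R\|_J=\inf_{Z\in\Pd\cap\Z[t]}|J|\sup_{t\in J}|(R-Z)'(t)|.
\]
This quantity is even and subadditive in $R$. The supremum of a polynomial over $J$ is comparable to its supremum over a bounded dilate of $J$. Hence
\begin{align}\label{osc}
\|R\|_{J'}\le\frac{|J'|}{|J|}\|R\|_J\quad(J'\subseteq J),\qquad|u_R(t)-u_R(t')|\lesssim\|R\|_J\quad(t,t'\in J).
\end{align}
For $A\ge1$ let $\cQ_A$ be the set of polynomials $q^{-1}\sum_{j=1}^da_jt^j$ with integers $1\le q\le A$ and $0\le a_j<q$. Then $\#\cQ_A\le A^{d+1}$. We call $R$ \emph{$A$-major on $J$} if $\|R-\rho\|_J\le A$ for some $\rho\in\cQ_A$. This property passes to subintervals of $J$.

\begin{lem}\label{weyl}
There is $C_0$ with the following property. Let $0<\tau\le1/2$, $J\in\D^*$, and let $H$ be a half of $J$. If $|\E_Hu_R|\ge\tau$, then $R$ is $\tau^{-C_0}$-major on $J$.
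\end{lem}

\begin{proof}
Let $n_0+1,\dots,n_0+N$ be the integers $n$ with $[n,n+1)\subseteq H$, and write $R(n_0+t)=\sum_j\alpha_jt^j$. If $|H|\le20/\tau$, reducing the $\alpha_j$ modulo one gives $\|R\|_J\lesssim\tau^{-d}$.

Otherwise $|\sum_{n=1}^Ne(R(n_0+n))|\ge\tau N/2$. By Weyl's inequality in its inverse form (see \cite[Proposition 4.3]{GT}) there are integers $1\le q\le\tau^{-C}$ and $a_j$ with $|\alpha_j-a_j/q|\le\tau^{-C}N^{-j}$ for $1\le j\le d$. Modulo constants and $\Z[t]$, the polynomial $q^{-1}\sum_{j\ge1} a_j(t-n_0)^j$ equals some $\rho\in\cQ_q$, and $\|R-\rho\|_J\lesssim\tau^{-C}$.
\end{proof}

\begin{lem}\label{bv}
There is $C_2\ge1$ such that for all $R\in\Pd$ and $H\in\D$
\[
\sum_{J\in\D^*,\,J\subseteq H}|J|\,|\E_Ju_Rh_J|\le C_2|H|.
\]
\end{lem}

\begin{proof}
Fix $t\in\R$ and $0<\tau\le1/2$. We count the $J\in\D^*$ with $t\in J$ and $|\E_Ju_Rh_J|\ge\tau$. Let $J^*$ be the largest one. By Lemma \ref{weyl}, $\|R-\rho\|_{J^*}\le A$ for some $\rho\in\cQ_A$, where $A=\tau^{-C_0}$. On $J\subseteq J^*$ the function $u_{R-\rho}$ is constant up to $O(A|J|/|J^*|)$, and $u_\rho$ has a period at most $A$. Therefore
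\[
|\E_Ju_Rh_J|\lesssim A|J|/|J^*|+A/|J|.
\]
So only $O(\log(1/\tau))$ intervals are counted. Summing over dyadic $\tau$ gives $\sum_{J\ni t}|\E_Ju_Rh_J|\lesssim1$, and we integrate this over $H$.
\end{proof}

\section{Estimates for some exponential sums}\label{sec3}

For a finitely supported $E:\Z\to\C$ let $[E]_r$ be the norm on $\ell^r(\Z)$ of the operator
\[
f\mapsto\sup_{R\in\Pd}\Big|\sum_nE(n)f(x-n)e(R(n))\Big|.
\]
This is a norm in $E$, it is at most $\|E\|_{\ell^1}$, and it is unchanged by reflections and linear modulations of $E$. Since $\widehat{K_0}\in L^1(\R)$, Fourier inversion gives for even $E$
\begin{align}\label{smooth}
[K_kE]_r\lesssim2^{-k}[E\one_{[1,2^{k+1}]}]_r.
\end{align}
Let $r_0=2^{d+1}$. Linearizing the supremum and interpolating, we find for each $1<r<\infty$ a number $\vartheta\in(0,1]$ with
\begin{align}\label{interp}
[E]_r\le[E]_{r_0}^{\vartheta}\|E\|_{\ell^1}^{1-\vartheta}.
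\end{align}
The Gowers norms are given by $\|E\|_{U^j}^{2^j}=\sum_{\mathbf h\in\Z^j}\sum_n\Delta_{\mathbf h}E(n)$, where $\Delta_{\mathbf h}=\Delta_{h_1}\cdots\Delta_{h_j}$ and $\Delta_hE(n)=E(n+h)\overline{E(n)}$. We normalize them by $\|E\|_{U^j[N]}=N^{-(j+1)/2^j}\|E\|_{U^j}$.

\begin{lem}\label{gvn}
Let $E$ be supported in an interval of length $N\ge1$, and let $v\in\Z^m$. Then, uniformly in $m$ and $v$,
\[
\Big\|\sup_{R\in\Pd}\Big|\sum_nE(n)f(x-nv)e(R(n))\Big|\Big\|_{\ell^{r_0}_x(\Z^m)}\lesssim N\|E\|_{U^{d+2}[N]}\|f\|_{\ell^{r_0}(\Z^m)}.
\]
\end{lem}

\begin{proof}
Let $j=d+1$ and $\Psi_x(n)=E(n)f(x-nv)$. The $U^j$ norm is unchanged by multiplication by $e(R)$. Thus the Cauchy--Schwarz inequality gives
\[
\sup_R\Big|\sum_n\Psi_x(n)e(R(n))\Big|^{r_0}\lesssim N^{r_0-j-1}\|\Psi_x\|_{U^j}^{r_0}.
\]
Expand the right side and sum over $x$ first. The factor involving $f$ then becomes independent of $n$, and by H\"older's inequality it is at most $\|f\|_{r_0}^{r_0}$ in modulus. Hence
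\[
\sum_x\|\Psi_x\|_{U^j}^{r_0}\le\|f\|_{r_0}^{r_0}\sum_{\mathbf h\in\Z^j}\Big|\sum_n\Delta_{\mathbf h}E(n)\Big|\lesssim\|f\|_{r_0}^{r_0}N^{j/2}\|E\|_{U^{j+1}}^{r_0}.
\]
Finally $\|E\|_{U^{j+1}}^{r_0}=N^{j/2+1}\|E\|_{U^{j+1}[N]}^{r_0}$.
\end{proof}

\subsection{The primes}
Let $c_q(n)=\sum_{(a,q)=1}e(an/q)=\sum_{l\mid(q,n)}\mu(q/l)\,l$ be the Ramanujan sum, and let
\[
\Lambda_{\le Q}=\sum_{q\le Q}\frac{\mu(q)}{\varphi(q)}c_q.
\]
For $k\ge0$ let $Q_k$ be the largest power of two not exceeding $\exp(k^{1/20})$.

We need one deep fact. Let $z=\exp((\log N)^{1/10})$, $\Pi=\prod_{p\le z}p$ and $\Lambda^z(n)=\frac{\Pi}{\varphi(\Pi)}\one_{(n,\Pi)=1}$. Leng \cite{Le}, using the inverse theorem of Leng, Sah and Sawhney \cite{LSS}, proved that for all $j\in\N$ and $D>0$
\begin{align}\label{leng}
\|(\Lambda-\Lambda^z)\one_{[1,N]}\|_{U^j[N]}\lesssim_{j,D}(\log N)^{-D}.
\end{align}
The passage from $\Lambda^z$ to $\Lambda_{\le Q}$ follows \cite{KMTT}; we include the proof.

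\begin{lem}\label{lemP}
For $1<r<\infty$, $D>0$ and $k\ge1$ we have $[(\Lambda-\Lambda_{\le Q_k})\one_{[1,2^{k+1}]}]_r\lesssim_D2^kk^{-D}$.
\end{lem}

\begin{proof}
Let $N=2^{k+1}$ be large and let $j=d+2$. For square-free $q$ we have $\sum_{n=1}^N|c_q(n)|\le2^{\omega(q)}N$, where $\omega$ counts prime factors. So our function has $\ell^1$ norm $O(kN)$, and by \eqref{interp} we may take $r=r_0$.

Since $\Lambda^z=\sum_{q\mid\Pi}\frac{\mu(q)}{\varphi(q)}c_q$, we can write $\Lambda^z-\Lambda_{\le Q_k}=E_1+E_2$. Here $E_1$ collects the $q\mid\Pi$ with $Q_k<q\le X=N^{2^{-j-2}}$, and $E_2$ those with $q>X$. By Rankin's trick,
\[
\|E_2\one_{[1,N]}\|_{\ell^1}\le NX^{-1/\log z}\prod_{p\le z}\Big(1+\frac{6}{p-1}\Big)\lesssim_DNk^{-D}.
\]

Next expand $\|E_1\one_{[1,N]}\|_{U^j[N]}^{2^j}$ into at most $N^{1/4}$ terms, indexed by tuples $(q_\iota)_{\iota\in\{0,1\}^j}$. In each term the function $\prod_\iota c_{q_\iota}(n+\iota\cdot\mathbf h)/\varphi(q_\iota)$ is summed over a convex body in $[-N,N]^{j+1}$. This function is bounded by one, and has period $L=\operatorname{lcm}(q_\iota)\le N^{1/4}$ in every variable. Replacing it by its mean costs $O(N^{-1/2})$ in total.

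The mean is a product over $p\mid L$. The factor at $p$ vanishes if $p$ divides only one $q_\iota$. Otherwise it is at most $4(p-1)^{-2}$ in modulus, because two distinct forms $n+\iota\cdot\mathbf h$ are jointly uniform modulo $p$, $|c_p|\le p-1$, and $|c_p|$ has mean at most $2$. Hence
\[
\|E_1\one_{[1,N]}\|_{U^j[N]}^{2^j}\lesssim N^{-1/2}+\sum_{L>Q_k}\frac{(2^{2^j+2})^{\omega(L)}}{\varphi(L)^2}\lesssim Q_k^{-1/2}.
\]
The lemma now follows from Lemma \ref{gvn} and \eqref{leng}.
\end{proof}

\subsection{The Piatetski--Shapiro primes}
Let $\kappa=2^{-d-6}$, and let $\g$ be as in Theorem \ref{thmPS}. In particular $\g\ge3/4$.

\begin{lem}\label{phase}
Let $I\subseteq(X,2X]$ be an interval. If $\Theta=|\theta|X^\g$ satisfies $X^{1/4}\lesssim\Theta\lesssim X^{5/2}$, then $\|e(\theta n^\g)\one_I(n)\|_{U^{d+2}[X]}\lesssim X^{-\kappa}$.
\end{lem}

\begin{proof}
Let $j=d+2$. The vectors $\mathbf h\in\Z^j$ with a zero coordinate contribute $O(X^j)$ to the $2^j$-th power of the unnormalized norm. For any other $\mathbf h$, the sum over $n$ is an exponential sum over an interval. Its phase is a $j$-fold difference of $\theta n^\g$, so its third derivative has size comparable to $\Theta HX^{-3}$, where $H=\prod_i(|h_i|/X)\le1$. By van der Corput's third derivative test \cite[Theorem 2.6]{GK} this sum is
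\[
\lesssim X\big((\Theta X^{-3})^{1/6}+X^{-1/4}+(\Theta H)^{-1/4}\big).
\]
Summing over $0<|h_i|\le X$ gives $O(X^{j+1-1/16})$.
\end{proof}

\begin{lem}\label{vaughan}
If $I\subseteq(P,2P]$ is an interval and $1\le|m|\le P^{1/4}$, then
\[
[\Lambda(n)e(mn^\g)\one_I(n)]_{r_0}\lesssim P^{1-\kappa/5}.
\]
\end{lem}

\begin{proof}
By duality we have to bound $\sum_{n\in I}\Lambda(n)e(mn^\g)\beta(n)$, where
\[
\beta(n)=\sum_x\tilde f(x)f(x-n)e(R_x(n)),\qquad\|\tilde f\|_{r_0'}=\|f\|_{r_0}=1,\quad R_x\in\Pd.
\]
Note that $|\beta|\le1$. We apply Vaughan's identity \cite[Proposition 13.4]{IK} with both parameters equal to $P^{1/6}$, and remove the logarithmic weight by partial summation. It remains to bound by $O(P^{1+\e-\kappa/4})$ the sums
\[
S_1=\sum_{b\le P^{1/3}}\Big|\sum_{a\in I_b}e(mb^\g a^\g)\beta(ab)\Big|,\qquad
S_2=\sum_{\substack{X<a\le2X,\ Y<b\le2Y\\ab\in I}}x_ay_b\,e(m(ab)^\g)\beta(ab).
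\]
Here $I_b\subseteq(P/b,2P/b]$ are intervals, $|x_a|,|y_b|\le1$, the product $XY$ is comparable to $P$, and by symmetry $P^{1/6}\lesssim Y\le X$.

For the inner sum in $S_1$ use Lemma \ref{gvn} with $v=b$, and Lemma \ref{phase} with $X=P/b$ and $\Theta=|m|P^\g$. This gives $S_1\lesssim\sum_b(P/b)^{1-\kappa}\lesssim P^{1-\kappa/2}$.

For $S_2$ the Cauchy--Schwarz inequality gives
\[
|S_2|^2\lesssim X\sum_{b,b'}\Big|\sum_{a\in I_{b,b'}}e\big(m(b^\g-b'^\g)a^\g\big)\beta(ab)\overline{\beta(ab')}\Big|
\]
with intervals $I_{b,b'}\subseteq(X,2X]$. As a function of $a$, the product $\beta(ab)\overline{\beta(ab')}$ has the same form as $\beta$, with $\Z^2$ in place of $\Z$ and the shift $v=(b,b')$. For $b\ne b'$ the relevant $\Theta$ satisfies
\[
X^{1/4}\lesssim P^\g/Y\lesssim\Theta\lesssim|m|P^\g\lesssim X^{5/2}.
\]
So Lemmas \ref{gvn} and \ref{phase} yield $|S_2|^2\lesssim X(XY+Y^2X^{1-\kappa})\lesssim P^{2-\kappa/2}$.
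\end{proof}

For $n\in\N$ let $\delta_n=(n+1)^\g-n^\g$. Put $\Lambda_\g(n)=\delta_n^{-1}\Lambda(n)$ if $n=\lfloor m^{1/\g}\rfloor$ for some $m\in\N$, and $\Lambda_\g(n)=0$ otherwise. Extend $\Lambda_\g$ to an even function vanishing at $0$. The next lemma is the counterpart of the main lemma of \cite{M}.

\begin{lem}\label{lemPS}
For $1<r<\infty$ there is $\chi>0$ such that $[(\Lambda_\g-\Lambda)\one_{[1,N]}]_r\lesssim N^{1-\chi}$.
\end{lem}

\begin{proof}
It suffices to consider $E=(\Lambda_\g-\Lambda)\one_{(P,2P]}$ with $P$ large. Since $\|E\|_{\ell^1}\lesssim P\log P$, by \eqref{interp} we may take $r=r_0$. The number of integers in $[n^\g,(n+1)^\g)$ is $\delta_n+\Phi(-(n+1)^\g)-\Phi(-n^\g)$, where $\Phi(t)=\{t\}-1/2$. Thus on $(P,2P]$
\[
E(n)=\Lambda(n)\delta_n^{-1}\big(\Phi(-(n+1)^\g)-\Phi(-n^\g)\big).
\]
Let $\eta=\kappa/20$ and $M=P^\eta$. Our assumption on $\g$ gives $\delta_n^{-1}\lesssim P^{\eta/2}$. By Vaaler's theorem \cite[Theorem A.6]{GK},
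\[
\Big|\Phi(t)-\sum_{0<|m|\le M}a_me(mt)\Big|\le\sum_{|m|\le M}b_me(mt),\qquad|a_m|\lesssim\frac1{|m|},\quad|b_m|\lesssim\frac1M.
\]
For $0<|m|\le M$ the second derivative test bounds the sums of $e(mn^\g)$ over subintervals of $[P,3P]$ by $O(P^{3/4})$. So the remainder contributes to $E$ a function of $\ell^1$ norm $O(P^{\eta/2}(P/M+P^{3/4})\log P)$.

The $m$-th main term is $a_m\Lambda(n)e(-mn^\g)\cdot\delta_n^{-1}(e(-m\delta_n)-1)$. The last factor has supremum and total variation $O(|m|)$ on $(P,2P]$. By partial summation and Lemma \ref{vaughan}, the main terms contribute $O(MP^{1-\kappa/5})$ to $[E]_{r_0}$. Altogether $[E]_{r_0}\lesssim P^{1-\eta/3}$.
\end{proof}

\section{The main lemma}\label{sec4}

In this section we fix a grid, a set $F\subseteq\R$ of finite measure, and a measurable function $f$ with $|f|\le\one_F$. We write
\[
a(J,R)=\E_J\,fu_Rh_J.
\]

\begin{defn}\label{def}
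Let $\T$ be a finite subset of $\D^*\times\Pd$ and let $A\ge1$. A pair $(J,R)$ is \emph{$(\T,A)$-covered} if there is $(I,\la)\in\T$ such that $J\subseteq I$ and $R-\la$ is $A$-major on $J$.

Given $\cG\subseteq\D^*$, we say that $(\T,A)$ is \emph{$\s$-adapted on $\cG$} if for all $I\in\D^*$ and $\la\in\Pd$
\begin{align}\label{adapted}
\sum_{\substack{J\in\cG,\ J\subseteq I\\(J,\la)\ \mathrm{not}\ (\T,A)\text{-}\mathrm{covered}}}|a(J,\la)|^2|J|\le\s^2|I|.
\end{align}
\end{defn}

If $(J,R)$ is covered, then so is $(J',R)$ for every $J'\subseteq J$. Taking $I=J$ in \eqref{adapted} shows that $|a(J,R)|\le\s$ whenever $J\in\cG$ and $(J,R)$ is not covered.

\begin{lem}\label{main}
There is $C_*$ with the following property. Let $0<\s\le1$ and let $(\T,A)$ be $\s$-adapted on $\cG$. Put
\[
\cU(s)=\sup_{R\in\Pd}\sup_\cR\Big|\sum_{J\in\cR}a(J,R)g_J(s)\Big|,
\]
where $\cR\subseteq\cG$ runs over those chains at $s$ for which no pair $(J,R)$ with $J\in\cR$ is $(\T,2A)$-covered. Then for every $C_*<\nu<\infty$
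\[
\|\cU\|_{L^\nu(\R)}\lesssim_\nu\s^{1-C_*/\nu}|F|^{1/\nu}.
\]
\end{lem}

We first show that small adapted families exist. This rests on a Bessel type inequality.

\begin{lem}\label{bessel}
Let $0<\s\le1$, and let $I_1,\dots,I_n\in\D^*$ have nonincreasing lengths. Suppose that $\zeta_i$ is supported in $I_i$, that $\|\zeta_i\|_2^2\le|I_i|$ and $\int f\zeta_i\ge\s|I_i|$, and that
\begin{align}\label{orth}
\Big|\int\zeta_i\overline{\zeta_{i'}}\Big|\le\frac{\s^2}{20}\int_{I_{i'}}(1+|\zeta_i|^2)\qquad\text{whenever $i<i'$ and $I_{i'}\subseteq I_i$.}
\end{align}
Then $\sum_i|I_i|\le4\s^{-2}|F|$.
\end{lem}

\begin{proof}
Let $M=\lceil4\s^{-2}\rceil\le5\s^{-2}$. The \emph{depth} of $i$ is the number of $j\le i$ with $I_j\supseteq I_i$. The indices whose intervals contain a given point have depths $1,2,3,\dots$ in this order. For $l\ge0$ let $\mathcal I_l$ be the set of indices of depth in $(lM,(l+1)M]$, and put
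\[
S_l=\sum_{i\in\mathcal I_l}|I_i|,\qquad\Omega_l=\bigcup_{i\in\mathcal I_l}I_i.
\]
The intervals indexed by $\mathcal I_l$ overlap at most $M$ times. So \eqref{orth} gives
\[
\Big\|\sum_{i\in\mathcal I_l}\zeta_i\Big\|_2^2\le S_l+\frac{\s^2M}{10}\sum_{i\in\mathcal I_l}\int_{I_i}(1+|\zeta_i|^2)\le2S_l.
\]
Integrating against $f$ we obtain $\s S_l\le|F\cap\Omega_l|^{1/2}(2S_l)^{1/2}$, that is, $S_l\le2\s^{-2}|F\cap\Omega_l|$. Every point of $\Omega_{l+1}$ lies in $M$ intervals indexed by $\mathcal I_l$, so $|\Omega_{l+1}|\le S_l/M$. Hence $S_{l+1}\le S_l/2$, while $S_0\le2\s^{-2}|F|$.
\end{proof}

\begin{lem}\label{energy}
There is $C_1$ such that for every $0<\s\le1/2$ some pair $(\T,A)$ is $\s$-adapted on $\D^*$ and satisfies
\[
A\le\s^{-C_1},\qquad\sum_{(I,\la)\in\T}|I|\le\s^{-C_1}|F|.
\]
\end{lem}

\begin{proof}
Let $\s_*=\s^3/(40C_2)$, $\tau=\s_*^2/20$ and $A=\tau^{-C_0}$. Starting from the empty set, we enlarge $\T$ in two stages. The word ``covered'' refers to $A$ and the current $\T$. A covered pair stays covered, so within each stage the selected intervals have nonincreasing lengths.

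\smallskip\noindent\textbf{Step 1.} As long as there is an uncovered pair $(I,\la)$ with $|a(I,\la)|>\s_*$, choose one with $|I|$ maximal and add it to $\T$. Let $(I_i,\la_i)$ be the $i$-th choice. Let $\zeta_i$ be a unimodular multiple of $u_{\la_i}h_{I_i}$ with $\int f\zeta_i\ge\s_*|I_i|$.

If $i<i'$ and $I_{i'}\subseteq I_i$, then $\la_{i'}-\la_i$ is not $A$-major on $I_{i'}$. The function $h_{I_i}h_{I_{i'}}$ is constant on each half of $I_{i'}$, so Lemma \ref{weyl} gives $|\int\zeta_i\overline{\zeta_{i'}}|\le\tau|I_{i'}|$. By Lemma \ref{bessel} with $\s_*$ in place of $\s$, the total length of the selected intervals never exceeds $4\s_*^{-2}|F|$. In particular the process stops. From now on $|a(J,R)|\le\s_*$ for all uncovered pairs.

\smallskip\noindent\textbf{Step 2.} As long as some $(I,\la)$ violates \eqref{adapted} with $\cG=\D^*$, choose one with $|I|$ maximal and add it to $\T$. Again denote the choices by $(I_i,\la_i)$. Let $\cJ_i$ be the set of $J\in\D^*$ with $J\subseteq I_i$ for which $(J,\la_i)$ is uncovered just before the $i$-th choice. Define $s_i>\s$, $\psi_i$ and $\zeta_i$ by
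\[
s_i^2|I_i|=\sum_{J\in\cJ_i}|a(J,\la_i)|^2|J|,\qquad\psi_i=\frac1{s_i}\sum_{J\in\cJ_i}\overline{a(J,\la_i)}\,h_J,\qquad\zeta_i=u_{\la_i}\psi_i.
\]
Then $\|\zeta_i\|_2^2=|I_i|$ and $\int f\zeta_i=s_i|I_i|$. By Step 1, the coefficients of $\psi_i$ are at most $\s_*/\s$ in modulus.

Let $i<i'$ and $I_{i'}\subseteq I_i$, and put $u=u_{\la_i-\la_{i'}}$. If $J\in\cJ_{i'}$, then all grid intervals between $J$ and $I_{i'}$ belong to $\cJ_{i'}$. Hence those halves $H$ of members of $\cJ_{i'}$ which are not themselves in $\cJ_{i'}$ partition $I_{i'}$, and $\psi_{i'}$ is constant on each of them. On the parent of such an $H$ the polynomial $\la_{i'}-\la_i$ is not $A$-major, so $|\E_Hu|<\tau$ by Lemma \ref{weyl}.

On $H$ the function $\psi_i$ is the sum of $\E_H\psi_i$ and of its terms with $J\subseteq H$. Lemma \ref{bv} therefore gives
\[
|\E_Hu\psi_i|\le\tau|\E_H\psi_i|+C_2\s_*/\s.
\]
Multiply by $|H|\,|\E_H\psi_{i'}|$, sum over $H$, and apply the Cauchy--Schwarz inequality:
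\[
\Big|\int\zeta_i\overline{\zeta_{i'}}\Big|\le\tau|I_{i'}|^{1/2}\|\zeta_i\|_{L^2(I_{i'})}+\frac{C_2\s_*}{\s}|I_{i'}|\le\frac{\s^2}{20}\int_{I_{i'}}(1+|\zeta_i|^2).
\]
By Lemma \ref{bessel} this stage also stops, with total length at most $4\s^{-2}|F|$. The final family is $\s$-adapted.
\end{proof}

\begin{proof}[Proof of Lemma \ref{main}]
Let $\s_j=2^{-j}\s$ and $(\T_0,A_0)=(\T,A)$. For $j\ge1$ let $(\T_j,A_j)$ be given by Lemma \ref{energy} for $\s_j$. We call a pair \emph{$j$-covered} if it is $(\T_j,2A_j)$-covered.

Fix $s$, $R$ and a chain $\cR$ as in the definition of $\cU(s)$. For $j\ge1$ let $\cR_j$ consist of those $J\in\cR$ for which $(J,R)$ is $j$-covered but not $i$-covered for any $0\le i<j$. Each $\cR_j$ is a chain. If $J\in\cR$ lies in no $\cR_j$, then $|a(J,R)|\le\s_j$ for every $j$, so $a(J,R)=0$.

Suppose that $\cR_j\neq\emptyset$, and let $J^*$ be its largest element. There are $(I,\la)\in\T_j$ and $\rho\in\cQ_{2A_j}$ such that $J^*\subseteq I$ and $\|R-\la'\|_{J^*}\le2A_j$, where $\la'=\la+\rho$. Only $O(\log(1/\s_j))$ intervals $J\in\cR_j$ have $|J|>\s_j|J^*|/(2A_j)$, and each of them satisfies $|a(J,R)|\le\s_{j-1}$.

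For the remaining $J\in\cR_j$, \eqref{osc} gives $\|R-\la'\|_J\le2A_j|J|/|J^*|\le1$ and
\[
a(J,R)=u_{R-\la'}(s)\,a(J,\la')+O(A_j|J|/|J^*|).
\]
The errors sum to $O(\s_j)$, and the factor $u_{R-\la'}(s)$ does not depend on $J$. Moreover, $(J,\la')$ is not $(\T_{j-1},A_{j-1})$-covered, since otherwise $(J,R)$ would be $(j-1)$-covered.

Put $b_J=a(J,\la')$ if $J\in\cG$, $J\subseteq I$ and $(J,\la')$ is not $(\T_{j-1},A_{j-1})$-covered, and put $b_J=0$ otherwise. Let $Z_{I,\la'}(s)$ be the supremum of $|\sum_Jb_Jg_J(s)|$ over all chains at $s$. We have shown that
\begin{align}\label{layer}
\Big|\sum_{J\in\cR_j}a(J,R)g_J(s)\Big|\lesssim\s_j\log(1/\s_j)\one_I(s)+Z_{I,\la'}(s).
\end{align}

By \eqref{adapted}, $\sum_{J\subseteq I'}|b_J|^2|J|\le\s_{j-1}^2|I'|$ for all $I'\in\D^*$. Thus $\sum_Jb_J(h_{J^+}-h_{J^-})$ is a Haar series supported in $I$ with dyadic BMO norm $O(\s_j)$. The inequalities of John--Nirenberg and Doob give $\|Z_{I,\la'}\|_\nu\lesssim_\nu\s_j|I|^{1/\nu}$.

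Now take the supremum of the left side of \eqref{layer} over $R$ and $\cR$. Its $\nu$-th power is dominated by the sum of the $\nu$-th powers of the right sides over all $(I,\la)\in\T_j$ and $\rho\in\cQ_{2A_j}$. So its integral is
\[
\lesssim_\nu\big(\s_j\log(1/\s_j)\big)^\nu\,(2A_j)^{d+1}\s_j^{-C_1}|F|\lesssim_\nu\s_j^{\nu-C_*}|F|,
\]
where $C_*=(d+2)C_1+1$. It remains to take $\nu$-th roots and sum over $j\ge1$.
\end{proof}

\section{Proof of Theorem \ref{thmZ}}\label{sec5}

Take $k_0=2$. By \eqref{equiv}, Lemma \ref{transfer} and the Hardy--Littlewood maximal theorem, it suffices to bound $\cS^1$ on $L^r(\R)$. By the Marcinkiewicz interpolation theorem for restricted weak type estimates, it is enough to prove that
\begin{align}\label{rwt}
|\{\cS^1f>t\}|\lesssim_rt^{-r}|F|\qquad(|f|\le\one_F,\ t>0)
\end{align}
for every $1<r<\infty$.

Since the $h_J$ are orthogonal, the pair $(\emptyset,1)$ is $1$-adapted on $\D^*$. Lemma \ref{main} gives $\|\cS^1f\|_\nu^\nu\lesssim_\nu|F|$ for all $\nu>C_*$. Choosing $\nu\ge r$ we obtain \eqref{rwt} for $t\ge1$.

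Let $t<1$ and $\s=t^r$. Let $\Omega$ be the union of all $J\in\D^*$ with $\E_J|f|>\s/2$, so that $|\Omega|\le2|F|/\s$. Let $\cG$ consist of the intervals of $\D^*$ which are contained in no such $J$.

We claim that $(\emptyset,1)$ is $\s$-adapted on $\cG$. If $I\notin\cG$, the sum in \eqref{adapted} is empty. If $I\in\cG$, consider the halves $H\notin\cG$ of the intervals $J\in\cG$ with $J\subseteq I$. They partition $I$ and satisfy $\E_H|f|\le\s$. Each $h_J$ occurring in \eqref{adapted} is constant on them. Bessel's inequality yields
\[
\sum_{J\in\cG,\,J\subseteq I}|a(J,\la)|^2|J|\le\sum_H|\E_Hfu_\la|^2|H|\le\s^2|I|,
\]
as claimed.

Every chain at a point $s\notin\Omega$ lies in $\cG$. So Lemma \ref{main} and Chebyshev's inequality give
\[
|\{\cS^1f>t\}|\lesssim_\nu t^{-r}|F|+t^{r(\nu-C_*)-\nu}|F|.
\]
Choosing $\nu\ge rC_*/(r-1)$ proves \eqref{rwt}, and with it Theorem \ref{thmZ}.\qed

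\section{Proof of Theorem \ref{thmP}}\label{sec6}

The operator $M^\Lambda$ is bounded on $\ell^r(\Z)$ for $r>1$ by \cite{W}. In view of \eqref{equiv} it suffices to bound $T_0^\Lambda$. For $Q=1,2,4,\dots$ let
\[
w_Q=\sum_{Q/2<q\le Q}\frac{\mu(q)}{\varphi(q)}c_q,\qquad k(Q)=\min\{k\ge0:Q_k\ge Q\}\ge(\log Q)^{20}.
\]
Replacing $\Lambda$ by $\Lambda_{\le Q_k}=\sum_{Q\le Q_k}w_Q$ at the scale $2^k$, we get
\[
\|T_0^\Lambda f\|_{\ell^r}\le\sum_Q\|T^{w_Q}_{k(Q)}f\|_{\ell^r}+\sum_{k\ge0}[K_k(\Lambda-\Lambda_{\le Q_k})]_r\|f\|_{\ell^r}.
\]
The last series converges by \eqref{smooth} and Lemma \ref{lemP}. So it is enough to find $\chi=\chi(r,d)>0$ with
\begin{align}\label{goal}
\|T^{w_Q}_{k(Q)}f\|_{\ell^r}\lesssim Q^{-\chi}\|f\|_{\ell^r}.
\end{align}

Consider first the weight $w(n)=l\one_{l\mid n}$, where $l\in\N$. On each residue class modulo $l$, the operator $\mathcal C_d^w$ is a copy of $\mathcal C^1_d$, and $M^w$ is dominated by a copy of the Hardy--Littlewood operator. By Theorem \ref{thmZ} and \eqref{equiv}, $T^w_{k_0}$ is bounded uniformly in $l$ and $k_0$. The formula for $c_q$ now gives, for all $1<r<\infty$,
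\begin{align}\label{crude}
\|T^{w_Q}_{k(Q)}f\|_{\ell^r}\lesssim\sum_{Q/2<q\le Q}\frac{2^{\omega(q)}}{\varphi(q)}\|f\|_{\ell^r}\lesssim Q^\e\|f\|_{\ell^r}.
\end{align}
The gain comes from the next lemma.

\begin{lem}\label{gain}
Let $\nu$ be an even integer, sufficiently large in terms of $d$. Let $Q$ be sufficiently large in terms of $\nu$ and $d$, and let $k_0=k(Q)$. If $|f|\le\one_F$, then
\[
\|\cS^{w_Q}f\|_{L^\nu(\R)}\lesssim_\nu Q^{-1/10}|F|^{1/\nu}.
\]
\end{lem}

Assume this for the moment. Since $\|w_Q\|_{\ell^\infty}\le Q$, Lemma \ref{transfer} shows that $T_{k(Q)}^{w_Q}$ has restricted type $(\nu,\nu)$ with constant $O(Q^{-1/10})$. Take $\nu>r$, and interpolate with \eqref{crude} at an exponent between $1$ and $r$. This gives \eqref{goal} for large $Q$, and \eqref{crude} covers the remaining $Q$. So Theorem \ref{thmP} follows from Lemma \ref{gain}.

To prove the lemma, write $w_Q(n)=\sum_{\xi\in\Gamma}G(\xi)e(\xi n)$. Here $\Gamma$ is the set of reduced fractions $\xi=a/q\in[0,1)$ with square-free $q\in(Q/2,Q]$, and $G(a/q)=\mu(q)/\varphi(q)$. Note that $\sum_\xi|G(\xi)|\le Q$. For $v\in\ell^2(\Gamma)$, with norm $\|v\|$, and for $s\in\R$ put
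\[
L_s(v)=\sum_{\xi\in\Gamma}G(\xi)e(\xi\lfloor s\rfloor)v_\xi.
\]
The next lemma is a variant of Bourgain's entropy argument \cite{B}.

\begin{lem}\label{moment}
Let $\nu\ge4$ be even and let $J$ be an interval with $|J|\ge Q^{2\nu}$. Let $v_1,\dots,v_n\in\ell^2(\Gamma)$, and put
\[
V=\max_i\|v_i\|+\sup_{i_0<\dots<i_m}\Big(\sum_{l=1}^m\|v_{i_l}-v_{i_{l-1}}\|^3\Big)^{1/3}.
\]
Then $\big(\E_{s\in J}\max_i|L_s(v_i)|^\nu\big)^{1/\nu}\lesssim_\nu Q^{-1/5}V$.
\end{lem}

\begin{proof}
First let $n=1$ and $\|v_1\|=1$. Write $L_s(v_1)=\sum_qF_q(\lfloor s\rfloor)$, grouping the fractions by their denominators. Let $x_q$ be the norm of the corresponding part of $v_1$. Then $\sum_qx_q^2=1$ and $|F_q|\le\varphi(q)^{-1/2}x_q$. The $q$ with $x_q>Q^{-1/4}$ satisfy $\sum x_q\le Q^{1/4}$, so they contribute $O(Q^{-1/4+\e})$ at every point.

For the other $q$ we have $|F_q|\lesssim Q^{-3/4+\e}$. Expand the $\nu$-th power of the modulus of their sum into at most $Q^\nu$ products, indexed by $(q_1,\dots,q_\nu)$. Each product has period at most $Q^\nu$, so its average over $J$ differs from its mean by $O(Q^{-\nu})$ times its supremum. The mean is zero if some prime divides exactly one $q_i$. In the other cases $q_1\cdots q_\nu$ is one of the $O(Q^{\nu/2})$ square-full numbers up to $Q^\nu$, which leaves $O(Q^{\nu/2+\e})$ tuples. So these $q$ contribute $O(Q^{-1/4+\e})$ to the norm. This settles the case $n=1$.

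In general, a maximal $2^{-j}V$-separated subset of $\{v_1,\dots,v_n\}$ has at most $8^j+1$ elements. Write each $v_i$ as a telescoping sum along these nets. At level $j$ there are at most $8^j+1$ distinct increments, each of norm $O(2^{-j}V)$. The case $n=1$ then gives the bound $Q^{-1/5}V\sum_{j\ge0}2^{-j}(8^j+1)^{1/\nu}$, and the series converges.
\end{proof}

\begin{proof}[Proof of Lemma \ref{gain}]
Let $R_\xi(t)=R(t)-\xi t$ and $\mathbf a(J,R)=(a(J,R_\xi))_{\xi\in\Gamma}$. Then
\[
\cS^{w_Q}f(s)=\sup_R\sup_\cR\Big|\sum_{J\in\cR}g_J(s)L_s(\mathbf a(J,R))\Big|.
\]
Let $(\T,A)$ be given by Lemma \ref{energy} for $\s=Q^{-4}$. Put $A'=2AQ$, and let $B$ be the power of two with $A'Q^2\le B<2A'Q^2$. Thus $B\le Q^C$. As $Q$ is large and $k_0\ge(\log Q)^{20}$, we have $2^{k_0}\ge BQ^{2\nu}$. Given $s$ and $R$, we split a chain at $s$ in two, according to whether $(J,R)$ is $(\T,A')$-covered or not.

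\smallskip\noindent\textbf{Step 1: the uncovered part.} If $(J,R)$ is not $(\T,A')$-covered, then no $(J,R_\xi)$ is $(\T,2A)$-covered. So this part is at most $Q\,\cU(s)$, with $\cU$ as in Lemma \ref{main} for $\cG=\D^*$. For $\nu\ge2C_*$ that lemma gives $\|Q\,\cU\|_\nu\lesssim Q^{-1}|F|^{1/\nu}$.

\smallskip\noindent\textbf{Step 2: reduction of the covered part to one phase.} Let $J^*$ be the largest interval in the covered part. There are $(I,\la)\in\T$ and $\rho\in\cQ_{A'}$ with $J^*\subseteq I$ and $\|R-\la'\|_{J^*}\le A'$, where $\la'=\la+\rho$. For grid intervals $J\subseteq I$ with $|J|\ge Q^{2\nu}$ define
\[
\mathbf m(J)=\big(\E_Jfu_{\la'_\xi}\big)_{\xi\in\Gamma},\qquad\mathbf b(J)=\mathbf a(J,\la').
\]
Then $\mathbf m$ is an $\ell^2(\Gamma)$-valued martingale on $I$, with differences $\mathbf b(J)h_J$. The points of $\Gamma$ are $Q^{-2}$-separated modulo one, so the large sieve inequality \cite[Theorem 7.7]{IK} gives $\|\mathbf m(J)\|\lesssim1$. For $s\in I$ put
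\[
Z_1(s)=\sup_{\cR}\Big|L_s\Big(\sum_{J\in\cR,\,J\subseteq I}\mathbf b(J)g_J(s)\Big)\Big|,\qquad
Z_2(s)=\max_{\substack{J\in\D^*\\s\in J\subseteq I}}\ \max_{J'}|L_s(\mathbf m(J'))|,
\]
where $J'$ runs over the $B$ grid intervals of length $|J|/B$ contained in $J$.

For intervals of the covered part with $|J|\le|J^*|/B$, \eqref{osc} shows that $\mathbf a(J,R)$ equals $u_{R-\la'}(s)\mathbf b(J)$ up to $O(A'|J|/|J^*|)$ in each coordinate. Together these intervals contribute at most $Z_1(s)+O(QA'/B)$.

There are $O(\log Q)$ other intervals $J$. On each of the $B$ parts $J'$ of such an interval, $h_Ju_{R-\la'}$ equals a unimodular constant up to $O(A'/B)$. Hence $|L_s(\mathbf a(J,R))|\le Z_2(s)+O(QA'/B)$. Since $QA'/B\le Q^{-1}$, the covered part is
\begin{align}\label{covered}
\lesssim\big(Z_1(s)+Z_2(s)+Q^{-1}\big)\log Q,\qquad\text{and }s\in I.
\end{align}

\smallskip\noindent\textbf{Step 3: estimates for $Z_1$ and $Z_2$.} We use the inequalities of Burkholder and L\'epingle for martingales with values in a Hilbert space, see \cite{PX}. They say that the $L^\nu$ norm of a martingale starting at zero is comparable to that of its square function, and dominates the $L^\nu$ norm of its $3$-variation.

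The martingale $\sum_{J\in\D^*,\,J\subseteq I}\mathbf b(J)g_J$ has the same square function as $\sum_{J\in\D^*,\,J\subseteq I}\mathbf b(J)h_J$, which is bounded. So the $3$-variations of both have $L^\nu(I)$ norm $O(|I|^{1/\nu})$. All their partial sums are constant on the grid intervals of length $2^{k_0-2}\varrho\ge Q^{2\nu}$. Applying Lemma \ref{moment} on each of these intervals, we obtain
\[
\|Z_1\|_{L^\nu(I)}+\Big\|\max_{J\in\D^*,\,s\in J\subseteq I}|L_s(\mathbf m(J))|\Big\|_{L^\nu_s(I)}\lesssim Q^{-1/5}|I|^{1/\nu}.
\]
To pass from $\mathbf m(J)$ to $\mathbf m(J')$ we use Lemma \ref{moment} with $n=1$, the boundedness of $\mathbf m$, and the orthogonality of martingale differences:
\begin{align*}
\sum_{J\in\D^*,\,J\subseteq I}\sum_{J'}\int_J|L_s(\mathbf m(J')-\mathbf m(J))|^\nu\,ds
&\lesssim Q^{-\nu/5}B\sum_{J}\sum_{J'}|J'|\,\|\mathbf m(J')-\mathbf m(J)\|^2\\
&\lesssim Q^{-\nu/5}B(\log B)|I|.
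\end{align*}
In the last step each difference $\mathbf b(J'')h_{J''}$ is counted at most $\log_2B$ times. It follows that the $\nu$-th power of \eqref{covered} has integral $O(Q^{C-\nu/5}|I|)$ over $I$.

\smallskip\noindent\textbf{Step 4.} Sum the last bound over $(I,\la)\in\T$ and $\rho\in\cQ_{A'}$. We have $\#\cQ_{A'}\sum_{\T}|I|\le Q^C|F|$. So the supremum of the covered parts has $L^\nu$ norm $O(Q^{C/\nu-1/5}|F|^{1/\nu})$, where $C$ depends only on $d$. Together with Step 1 this proves the lemma for $\nu\ge\max\{10C,2C_*\}$.
\end{proof}

\section{Proof of Theorem \ref{thmPS}}\label{sec7}

Let $w$ be the weight in Theorem \ref{thmPS}. We have $\delta_n^{-1}=\g^{-1}n^{1-\g}+O(n^{-\g})$, and the sum of $\Lambda(n)n^{-\g}$ over the proper prime powers converges because $\g>1/2$. So the kernel $(w(n)-\g\Lambda_\g(n))/n$ is summable. By \eqref{equiv} it suffices to bound $T_0^{\Lambda_\g}$ and $M^{\Lambda_\g}$.

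We write $\Lambda_\g=\Lambda+(\Lambda_\g-\Lambda)$ at each scale, and dominate the supremum of the error terms by their sum. In view of \eqref{smooth} and the nonnegativity of $\Lambda_\g$, this gives
\[
\|T_0^{\Lambda_\g}f\|_{\ell^r}+\|M^{\Lambda_\g}f\|_{\ell^r}\lesssim\|T_0^{\Lambda}f\|_{\ell^r}+\|M^{\Lambda}f\|_{\ell^r}+\sum_{k\ge0}2^{-k}[(\Lambda_\g-\Lambda)\one_{[1,2^{k+1}]}]_r\|f\|_{\ell^r}.
\]
The first two terms on the right are $O(\|f\|_{\ell^r})$ by Section \ref{sec6}. By Lemma \ref{lemPS} the series is dominated by $\sum_k2^{-\chi k}\|f\|_{\ell^r}$. This proves Theorem \ref{thmPS}.\qed

\end{document}
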